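# Dynamic Maximal Matching Against an Adaptive Adversary in Subpolynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wajc showed how to maintain a $(2+\varepsilon)$-approximate matching against an adaptive adversary in $\mathrm{poly}(\log n,1/\varepsilon)$ update time. We remove the $\varepsilon$. Against the same adversary, we maintain a maximal matching in a general graph in $n^{o(1)}$ update time. The best previous bound for this problem was $n^{1/2+o(1)}$.

## 1. Introduction

A simple graph on $n$ vertices, initially empty, undergoes edge insertions and deletions. The adversary is *adaptive*: before each update it sees the algorithm's entire state, including all past random bits.

**Previous results.** Wajc [1] gave a Las Vegas $(2+\varepsilon)$-approximate matching algorithm in this model, with worst-case update time $\mathrm{poly}(\log n,1/\varepsilon)$ with high probability. Kiss [2] obtained such a bound deterministically. Bhattacharya, Kiss, Sidford and Wajc [3] obtained amortized time $\varepsilon^{-3}\log n$ deterministically and $\varepsilon^{-3}(\log\log n)^2$ with high probability, up to factors polylogarithmic in $1/\varepsilon$. All these bounds grow polynomially in $1/\varepsilon$, and the matchings need not be maximal.

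Against an oblivious adversary the $\varepsilon$ is unnecessary. A maximal matching, which is 2-approximate, can then be maintained in constant amortized or polylogarithmic worst-case time [4, 5, 6]. Against an adaptive adversary, the known bounds for maximal matching are polynomial:

| Source | Update time | Type |
|---|---|---|
| Neiman, Solomon [7] | $O(\sqrt m)$ for $m$ edges | deterministic, worst-case |
| Bernstein, Bhattacharya, Kiss, Saranurak [8] | $\tilde O(n^{8/9})$; $\tilde O(n^{3/4})$ | deterministic; randomized (both amortized) |
| Chuzhoy, Khanna, Song [9] | $n^{1/2+o(1)}$ | deterministic, amortized |

**Theorem 1.** *A maximal matching can be maintained against an adaptive adversary, over any polynomially long update sequence, with update time*
$$T(n)=2^{O(\log^{8/9}n\,\log\log n)}=n^{o(1)}.$$
*The output is always a maximal matching. Initialization takes $nT(n)$ time. The update bound holds with high probability in either of two forms:*

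1. *amortized, with a single explicitly maintained matching;*
2. *worst-case, where the algorithm stores $n^{o(1)}$ mate arrays and after each update points to one that holds a maximal matching of the current graph.*

This strengthens Wajc's guarantee from $2+\varepsilon$ to maximality, and improves the best bound for maximal matching from $n^{1/2+o(1)}$ to $n^{o(1)}$. It is also faster than the bounds of [1, 2, 3] whenever $\varepsilon\le 2^{-\log^{0.9}n}$. For fixed $\varepsilon$ those approximate algorithms remain faster. We do not obtain polylogarithmic time or a deterministic algorithm.

**Approach.** Every dense graph contains *pieces*, which are nearly regular bipartite expanders (§3). In a piece we can maintain an exactly perfect matching under adversarial changes (§4). Its vertices therefore stay matched, and their other edges cannot violate maximality. We hide these vertices and recurse on a sparser instance (§5).

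The difficulty is that some remaining vertices have high degree and must be matched, although all their neighbours may later be hidden. Each piece therefore leaves a few random *ports* visible. In the recursive instance, an outside vertex takes a port in place of its hidden neighbour. The piece then gives up that neighbour and matches the port instead.

**Borrowed ideas.** Alternating random walks come from Goel, Kapralov and Khanna [10]. Our router adapts the hierarchy of Ghaffari, Kuhn and Su [11]. Regularizing an expander by random deletions, and using robustly matchable graphs, are inspired by [12]. Finding small dense sets by short walks is in the spirit of [13, 14]. High-degree vertices also receive priority in [7, 8, 9]. The conversion from batches to worst-case time follows [15, 16, 2].

## 2. Conventions and tools

By adding isolated vertices, assume that $n=2^\ell$ is sufficiently large. Put
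$$t=\lceil\ell^{2/3}\rceil,\qquad b=\ell^t,\qquad \xi=\ell^{-16},\qquad \delta=\ell^{-40t}.$$
We write $\hat O(x)$ for $x\,\ell^{O(t)}$. This absorbs the cost of search trees and $O(\log n)$-bit arithmetic.

"Whp" means with probability $1-n^{-C}$, for any desired constant $C$, *conditioned on the past*. Every random choice uses fresh bits. We use polynomially many whp events, so by a union bound we assume that all of them hold.

The *$d$-core* of a graph is what remains after repeatedly deleting vertices of degree below $d$. Each deletion removes fewer than $d$ edges. If the core is empty, the deletion order gives an orientation with out-degrees below $d$.

We use standard Chernoff bounds, including the following sequential form:

**(C)** If the conditional expectations of variables $X_i\in[0,1]$ always sum to at most $\mu$, then whp $\sum X_i\le2\mu+\ell^2$.

We also use these published results.

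- **Expander decomposition** [17, Theorem 1.2]. In time $O(m\log^4m/\phi)$ one can whp partition an $m$-edge graph into clusters, with $O(\phi m\log^3m)$ edges between clusters. Each cluster has conductance at least $\phi$, even with volumes measured by the original degrees.
- **Cheeger's inequality.** Conductance at least $\phi$ implies that the second eigenvalue of the normalized adjacency matrix is at most $1-\phi^2/2$.
- **Matrix Chernoff and Bernstein** [18]. Let $X_i$ be independent matrices of dimensions at most $n$ and norm at most $R$.
  - If they are positive semidefinite and $\|\sum\mathbb EX_i\|\le\mu$, then $\Pr[\|\sum X_i\|\ge(1+\gamma)\mu]\le ne^{-\gamma^2\mu/(3R)}$ for $0<\gamma\le1$.
  - If they have mean zero and $\|\sum\mathbb EX_iX_i^T\|,\|\sum\mathbb EX_i^TX_i\|\le v$, then $\Pr[\|\sum X_i\|\ge\gamma]\le2ne^{-\gamma^2/(2v+2R\gamma/3)}$.

## 3. Finding pieces

An **$r$-piece** is a bipartite graph with sides of equal size $N$ and edge weights in $(0,1/r]$ such that:

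- **(P1)** every weighted degree lies in $[1-\xi,1+\xi]$;
- **(P2)** the $N\times N$ weight matrix has second singular value at most $1-\ell^{-9}$;
- **(P3)** every set $S$ of at most $\delta N$ vertices spans weight at most $\xi|S|/4$.

By (P1), $N\ge r/2$.

**Proposition 2 (packing).** *There is $\Gamma=\hat O(1)$ with the following property. Let $H$ have $m$ edges and maximum degree at most $\Delta$, and let $2^{\ell^{3/4}}\le d\le\Delta$. In time $\hat O(m\Delta/d)$ one can whp find vertex-disjoint $(d/\Gamma)$-pieces in $H$, and orient the edges not touching them with out-degrees at most $d$. If $H$ comes with a bipartition, the pieces respect it.*

We need three lemmas. In them, all degree parameters are at least $\ell^{100}$. Call a bipartite graph *$D$-almost-regular* if its degrees lie in $[D/\ell^3,D]$.

**Lemma 3.** *Given a graph with $N$ vertices and degrees in $[d,D]$, one can whp find in near-linear time a $D'$-almost-regular subgraph with $D'\ge d$ and at least $Nd/(\ell^3D)$ vertices.*

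*Proof.* Let $m\ge Nd/2$ be the number of edges and let $\beta=2(\ell+1)^2$. Take a bipartition cutting at least half the edges, using the given one if there is one. Group each side dyadically by degree. Some two classes $L,R$ are joined by at least $m/\beta$ edges. Say their degrees lie in $(a/2,a]$ and $(a'/2,a']$, where $d\le a\le a'\le2D$.

We have $|L|\le4m/a$ and $|R|\le4m/a'$. Since $|L||R|\ge m/\beta$, also $m/a'\ge a/(16\beta)$.

Keep each vertex of $L$ with probability $a/a'$. Whp the resulting bipartite graph has degrees at most $2a$, at most $12m/a'$ vertices, and at least $ma/(2\beta a')$ edges. Its $a/(48\beta)$-core has at least $ma/(4\beta a')$ edges, and hence at least $m/(4\beta a')$ vertices. Take this core, with $D'=2a$. ∎

Put $\eta=\ell^{-33}$, $\zeta=\ell^{-35}$ and $g=n^{1/t}\le2^{\ell^{1/3}}$. Given a degree bound $D$, call a nonempty set *thick* if it induces minimum degree at least $\eta D$.

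**Lemma 4.** *Let $H$ have $N$ vertices and maximum degree at most $D$. In time $\hat O(ND)$ one can remove disjoint vertex sets so that whp no thick set of size at most $\delta N$ remains. Each removed set has size at most $N/b$ and induces minimum degree at least $d'=\zeta D/(4g)$.*

*Proof.* Assume $\delta N\ge1$, and treat removed vertices as isolated. Put $\alpha=\zeta^t/(2g)$, so that $\alpha/(b(t+1))\ge2\delta$. Let $A$ be the current adjacency matrix divided by $D$, and let $F=\sum_{j=0}^tA^j$. The row and column sums of $F$ are at most $t+1$.

One trial proceeds as follows.

1. Choose a uniformly random power of two $x\in[1,2\delta N]$.
2. Choose $q=\lfloor\alpha N/(b(t+1)x)\rfloor\ge1$ independent uniform seed vertices. Note that $qx/N\ge\delta$.
3. Compute $\{u:\sum_{\text{seeds }v}F(v,u)\ge\alpha/x\}$. This set has size at most $q(t+1)x/\alpha\le N/b$.
4. Remove the $d'$-core of the subgraph it induces.

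A trial takes $\hat O(ND)$ time. Let $T$ be the union of all current thick sets of size at most $\delta N$. We show that a trial removes at least $\delta^3|T|$ vertices of $T$ in expectation. Since $T$ never grows, $\ell^2/\delta^3$ trials then suffice.

Suppose $T\ne\emptyset$. Unions of thick sets are thick, so there is a thick $S\subseteq T$ with $\delta|T|\le|S|\le2\delta N$.

Fix $v\in S$ and put $U_0=\{v\}$. Given $U_j\subseteq S$, group the vertices of $S$ having neighbours in $U_j$ dyadically by the number of such neighbours. Let $U_{j+1}$ be the class that accounts for the most adjacent pairs. It accounts for at least $\eta D|U_j|/(\ell+1)\ge2\zeta D|U_j|$ pairs. So each of its vertices has at least $\zeta D|U_j|/|U_{j+1}|$ neighbours in $U_j$. By induction,
$$A^j(v,u)\ge\zeta^j/|U_j|\qquad(u\in U_j).$$

Since $g^t=n$, some $j<t$ has $|U_{j+1}|\le g|U_j|$. Then $U_j\cup U_{j+1}$ has at most $2g|U_j|$ vertices and spans at least $\zeta D|U_j|$ edges. Its $d'$-core $C_v$ has at least $\zeta D|U_j|/2$ edges, and so at least $\zeta|U_j|$ vertices. Let $x_v$ be the power of two with $x_v\le|U_j|<2x_v$. Then
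$$|C_v|\ge\zeta x_v,\qquad F(v,u)\ge\alpha/x_v\quad(u\in C_v).$$
Thus the trial removes all of $C_v$ if $x=x_v$ and $v$ is a seed.

For fixed $x$, let $n_u$ count the $v\in S$ with $x_v=x$ and $u\in C_v$. The column sums of $F$ give $n_u\le(t+1)x/\alpha$, so $qn_u/N\le1$. Hence $u$ is removed with probability at least $qn_u/(2N)$. Summing over $u$ and averaging over $x$, the trial removes in expectation at least $\zeta\delta|S|/(2(\ell+1))\ge\delta^3|T|$ vertices of $S$. ∎

**Lemma 5.** *Let $H$ be bipartite, with at most $N$ vertices, maximum degree at most $D$, at least $ND/(4\ell^3)$ edges, and no thick set of size at most $\delta N$. In time $\hat O(ND)$ one can whp find disjoint $(D/\ell^{16})$-pieces covering $\Omega(N/\ell^3)$ vertices.*

*Proof.* Take the $D/(8\ell^3)$-core and decompose it with $\phi=\ell^{-4}$. The clusters contain $\Omega(ND/\ell^3)$ edges. Consider a cluster with $m>0$ edges and internal degrees $d_v$. Conductance applied to single vertices gives $d_v\ge D/\ell^8$. In particular, $m\ge D^2/\ell^{16}$.

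Keep each vertex $v$ independently with probability $p_v=d_v/D$. Give each edge $uv$ the weight
$$w_{uv}=\frac{D}{d_ud_v}\le\frac{\ell^{16}}D,$$
and put $w_{uv}=0$ for non-edges. Every vertex, kept or not, has expected weight exactly 1 to kept vertices. Whp all these weights are $1\pm\xi/100$, and each side keeps $(1\pm\xi/100)m/D$ vertices.

Let $B$ be the normalized biadjacency matrix minus its top singular component:
$$B_{uv}=\frac{\mathbf 1[uv\text{ is an edge}]}{\sqrt{d_ud_v}}-\frac{\sqrt{d_ud_v}}m.$$
By Cheeger's inequality, $\|B\|\le\sigma:=1-\ell^{-8}/2$.

First restrict $B$ to the kept rows, scaling row $u$ by $p_u^{-1/2}$. Each scaled row has squared norm at most $\ell^{16}/D$. By matrix Chernoff applied to the outer products of the rows, the new matrix whp has squared norm at most $(1+\xi)\sigma^2$.

Now do the same to the columns. The scaled column $v$ has squared norm
$$\sum_{u\text{ kept}}(w_{uv}-D/m)^2\le2\ell^{16}/D+2D/m\le4\ell^{16}/D.$$
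So whp the final matrix has norm at most $(1+\xi)\sigma\le1-\ell^{-9}$. Its entries are $w_{uv}-D/m$, so it differs from the weight matrix by a matrix of rank one. This proves (P2).

Equalize the sides by deleting a uniformly random subset of the larger one. Whp each vertex loses weight at most $\xi/10$, which gives (P1). Singular values do not increase.

Finally, a nonempty set $S$ of size at most $\delta N$ has an empty $\eta D$-core. It therefore spans weight at most $\eta\ell^{16}|S|\le\xi|S|/4$, which gives (P3). Summing $m/D$ over the clusters gives the claimed coverage. ∎

*Proof of Proposition 2.* Process a $D$-almost-regular graph with $N$ vertices as follows. Apply Lemma 4.

- If at most $N/(4\ell^3)$ vertices are removed, then at least $ND/(4\ell^3)$ edges remain. Apply Lemma 5 to the remainder.
- Otherwise, apply Lemma 3 to each removed set and recurse on the results.

The recursion depth is at most $\log_bn\le\ell^{1/3}$, and the graphs at each depth are disjoint. Each level loses a factor of at most $g\ell^{O(1)}$, both in the degree parameter and in the number of vertices. The total loss is $(g\ell^{O(1)})^{\ell^{1/3}+1}=\hat O(1)$.

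While the $d$-core of $H$ is nonempty, apply Lemma 3 and this procedure to it, and delete the vertices of the pieces found. All degree parameters stay above $d/\hat O(1)\ge\ell^{100}$, and we obtain $(d/\hat O(1))$-pieces. Each iteration takes $\hat O(m)$ time and deletes a $1/\hat O(\Delta/d)$ fraction of the core's vertices. After $\hat O(\Delta/d)$ iterations the core is empty, which gives the orientation. ∎

## 4. Perfect matchings in a piece

Fix a piece with side size $N$ whose edges may be deleted. A **state** is a vertex subset together with the undeleted edges inside it. It is **admissible** if its sides have equal size at least $N/2$ and all its weighted degrees are at least $1-\ell^{-12}$.

**Proposition 6.** *Suppose a piece passes through at most $\ell$ adaptively chosen admissible states. Whp one can maintain a perfect matching of the current state. Initialization takes $\hat O(1)$ time per edge of the piece. A transition takes $\hat O(x)$ time, where $x$ counts the vertices entering or leaving and the edges deleted.*

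We maintain a bijection $M$ from the left side of the state to the right side. A pair $(u,M(u))$ is *false* if it is not an edge. The *residual digraph* has the left vertices as nodes, with an arc $u\to u'$ whenever $uM(u')$ is an edge.

Forward and backward random walks choose arcs in proportion to their weights. A step takes $\hat O(1)$ time whp, by rejection sampling from the piece's original adjacency lists.

### 4.1 Mixing

Put $\tau=\ell^{11}$. A distribution is *near-uniform* if it is pointwise within a factor $1\pm o(1)$ of uniform.

**(M)** Let $P$ be a stochastic matrix on at most $n$ nodes, with $\|xP\|_2\le(1-\ell^{-9}/2)\|x\|_2$ for every zero-sum $x$. Let $\mu$ be near-uniform with $\mu P=(1\pm\gamma)\mu$ pointwise, where $\gamma\tau=o(1)$. Then:

- $\mu P^i=(1\pm2\gamma\tau)\mu$ for $i\le\tau$, so the column sums of $P^i$ are at most 2;
- every row of $P^\tau$ equals $(1\pm1/n)\mu P^\tau$.

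The first claim follows by induction. For the second, apply the contraction $\tau$ times to the difference between a point mass and $\mu$.

For any admissible state and *any* bijection, both walks satisfy (M) with $\mu$ uniform and $\gamma=O(\ell^{-12})$. Indeed, their column sums are $1\pm O(\ell^{-12})$. Taking a submatrix does not increase singular values. Removing the deleted edges and normalizing the rows change the matrix by $O(\ell^{-12})$ in norm, since the change has absolute row and column sums of that order. The bijection only permutes rows or columns. So
$$\sigma_1(P)\le1+O(\ell^{-12}),\qquad \sigma_2(P)\le1-\ell^{-9}+O(\ell^{-12}).$$
Let $e$ be the constant unit vector and $x\perp e$ a unit vector. Then $\|eP\|\ge1$ and $\|xP\|^2+\|eP\|^2\le\sigma_1^2+\sigma_2^2$. This gives the contraction.

### 4.2 Routing

**Lemma 7.** *For a fixed admissible state and bijection, one can whp build a router in $\hat O(N)$ time. Given nodes $u,v$, it whp returns a directed walk from $u$ to $v$ in $\hat O(1)$ time. Suppose a query is random, with each node being the source with probability at most $3/N$, and likewise the target. Then each node lies on the walk with probability at most $\Gamma'/N$, where $1\le\Gamma'=\hat O(1)$.*

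*Proof.* Form nested partitions of the nodes into blocks. Level 0 has one block. A block $B$ splits as evenly as possible into $\min(b,|B|)$ blocks of the next level. At some level $h\le\ell^{1/3}$, all blocks are singletons.

Let $\mu$ be the law of a $\tau$-step forward walk from a uniform node. It is near-uniform. Let $\mu_B$ be $\mu$ conditioned on $B$.

We construct samplers $\mathcal W_j$ with two properties:

- For $u$ in a level-$j$ block $B$, $\mathcal W_j(u)$ is a walk from $u$ of length at most $\tau(2\tau)^j$, whose endpoint has law $(1\pm\gamma_j)\mu_B$.
- The *load* $\max_z\sum_u\Pr[\mathcal W_j(u)\text{ visits }z]$ is at most $L_j$.

Let $\mathcal W_0$ be the $\tau$-step forward walk. By (M), we may take $\gamma_0=1/n$ and $L_0=2(\tau+1)$.

Given $\mathcal W_j$, let $u$ lie in a level-$(j+1)$ block $C\subseteq B$. Sample $\mathcal W_j(u)$, and call its endpoint $y$. Sample $\mathcal W_j(y)$ repeatedly until it ends in $C$, and append only the successful sample. This takes $O(b\ell^2)$ attempts whp. The final endpoint has law $(1\pm3\gamma_j)\mu_C$.

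Summed over $u\in C$, the probability of a given $y$ is at most $2|C|/|B|$. Each attempt succeeds with probability at least $|C|/(2|B|)$. So the appended walks contribute at most
$$4\sum_{y\in B}\Pr[\mathcal W_j(y)\text{ visits }z\text{ and ends in }C]$$
to the load at $z$. Summing over all $C$, the combined walks have load at most $5L_j$.

Store $b$ independent combined walks from each node. Whp, choosing uniformly among the stored walks has load $O(L_j)$. Let $P$ be the resulting endpoint matrix on $C$. By Chernoff,
$$\mu_CP=\bigl(1\pm O(\gamma_j+\ell/\sqrt b)\bigr)\mu_C.$$
The matrix $P-\mathbb EP$ is a sum of independent terms $b^{-1}e_u(e_z-\mathbb Ee_z)^T$, one for each stored walk from $u$ with random endpoint $z$. Matrix Bernstein with $R=v=2/b$ gives $\|P-\mathbb EP\|\le1/4$ whp. Also $\|\mathbb EP-\mathbf 1\mu_C\|=O(\gamma_j)$. Thus $P$ contracts zero-sum vectors by a factor of at most $1/2$.

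Let $\mathcal W_{j+1}$ concatenate $\tau$ randomly chosen stored walks. By (M),
$$\gamma_{j+1}=O(\tau)(\gamma_j+\ell/\sqrt b),\qquad L_{j+1}=O(\tau)L_j.$$
Since $O(\tau)^{h+1}=\ell^{O(\ell^{1/3})}=b^{o(1)}$, all errors are $o(1/\tau)$, as the argument requires. All loads and lengths are $\hat O(1)$, and the construction takes $\hat O(N)$ time.

To route, put $u_0=u$. For $j=0,\dots,h-1$, sample $\mathcal W_j(u_j)$ until it ends in the level-$(j+1)$ block of $v$. Append that sample and call its endpoint $u_{j+1}$. Then $u_h=v$.

For $j\ge1$, the node $u_j$ is near-uniform on the level-$j$ block of $v$. Hence, for a random query, $\Pr[u_j=y]\le6/N$ for all $j$ and $y$. Each conditioning event has probability at least $1/(4b)$. So any node is visited with probability at most $\sum_j24bL_j/N$. ∎

### 4.3 Repairing the matching

*Proof of Proposition 6.* Keep a router for a snapshot of the residual digraph. A snapshot needs only a copy of the bijection and timestamps on edge deletions.

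A node is *touched* when it enters, leaves, changes partner, or is the left endpoint of a deleted edge. It is *dirty* if it has been touched since the snapshot. A snapshot walk with no dirty node is still a walk.

On a transition, pair the vertices that lack partners arbitrarily. This leaves $O(x)$ false pairs, which we repair one at a time.

Before each repair, and at the end, count the touches made during this transition since the last rebuild. If there are more than $N/(20\ell\Gamma')$, rebuild the router. Thus at most $N/(20\Gamma')$ nodes are dirty during any repair. Rebuilding costs $\hat O(1)$ per touch of the current transition.

To repair $(u,M(u))$, take a forward and a backward $\tau$-step walk from $u$ in the current digraph. Let them end at $u^+$ and $u^-$. By (M), each endpoint takes any given value with probability at most $3/N$. If neither is dirty, ask the router for a walk from $u^+$ to $u^-$. With probability at least $1-7/20$, neither the endpoints nor this walk contain a dirty node. Repeat until that happens, which takes at most $\ell^2$ attempts whp.

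We now have a closed walk through $u$. Extract a simple directed cycle through $u$. For each arc $z\to z'$ of the cycle, give $z$ the old partner of $z'$. All the new pairs are edges, so the number of false pairs drops. The repair takes $\hat O(1)$ time and makes $\hat O(1)$ touches.

To initialize, start with an arbitrary bijection, build a router, and repair in the same way. ∎

## 5. Degree reduction

### 5.1 The recursive problem

Let $k=\lceil\ell^{1/9}\rceil$ and $s=2^{\lfloor\ell/(k+3)\rfloor}$. Let $\lambda$ be the power of two in $[\ell^{50},2\ell^{50})$, and let $K=\lambda^{k+2}$. For $0\le i\le k$, put
$$\Delta_i=n(K/s)^i,\qquad c_i=n/(\lambda s)^i,\qquad \rho_i=\lambda^{i-k-1}.$$
Note that $\lambda^{O(k^2)}=\hat O(1)$ and $\ell^{O(kt)}=s^{o(1)}$.

In a **level-$i$ instance**, each of the $n$ vertices has a *type* in $\{1,\dots,i\}\cup\{\infty\}$. Vertices of finite type are *clients*, and the others are *ordinary*. The instance has edges and directed arcs, with no parallel copies, such that:

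- edges join ordinary vertices, and each vertex has at most $\Delta_i$ edges;
- each arc goes from a client to a vertex of strictly larger type, called its *head*;
- each client has between $c_i/2$ and $c_i$ outgoing arcs;
- each vertex has at most $\rho_ic_i$ incoming arcs.

A **solution** is a matching of edges and arcs that covers every client and at least one endpoint of every edge. At level 0, this is exactly a maximal matching.

A **batch** turns one instance into another. Its *size* is the number of edge and arc insertions and deletions, plus $\Delta_i$ for each type change. A reinserted edge or arc counts as a new object.

A **solver of cost $T$** starts with all vertices ordinary and isolated. It processes up to $\ell$ adaptively chosen batches. Whp it handles a batch of size $U$ in time $TU$ and reports the changes to its solution.

**Proposition 8.** *For $i<k$, a level-$(i+1)$ solver of cost $T$ yields a level-$i$ solver of cost $\ell^{O(kt)}(s^2+T)$.*

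The rest of this section proves this. Write $\Delta,c,\rho$ for the parameters at level $i$ and $\Delta',c',\rho'$ for those at level $i+1$. Put
$$d=\rho c/s,\qquad r=d/\Gamma,\qquad \theta=\xi r,\qquad p=\ell^{-20}.$$
The definitions give $\rho\le\lambda^{-2}$, $\rho K\ge\lambda$, and
$$s^2\le\theta\le r\le d\le c'\le\Delta/s,\qquad \Delta'/r=\hat O(1),\qquad \Delta/r=\hat O(s).\tag{1}$$

### 5.2 Members and expulsion

We maintain a collection of $r$-pieces made of edges or arcs. Each has a shrinking set of *members*, initially all its vertices, with equally many on both sides. Member sets are disjoint. A vertex that is a member of no piece is *loose*. For any piece, $N$ denotes its original side size.

Each piece has a *rank*. A piece of rank $j\le i$ has type-$j$ clients on one side, and vertices of a single larger type on the other. A piece of rank $\infty$ consists of ordinary vertices.

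The operation **Expel$(X)$** acts on each piece that has $x>0$ members in $X$. If $x>\delta N/8$, it dissolves the piece. Otherwise it starts with the set $P$ of those $x$ members and applies these rules as long as possible:

1. If another member has weight more than $\xi$ to $P$ in the original piece, add it to $P$.
2. Otherwise, if $P$ is unbalanced, add any member from the side on which $P$ is smaller.

It then removes $P$ from the members. We call a vertex *released* when Expel ends its membership.

While $|P|\le\delta N$, property (P3) shows that rule 1 has added at most $|P|/4$ vertices. Rule 2 has added at most $|P|/2$, because each use lowers the imbalance and each other vertex raises it by at most one. Hence $|P|\le4x\le\delta N/2$ throughout. We conclude:

**(E)** Expel$(X)$ releases at most $16|X|/\delta$ vertices. Each surviving piece loses at most $\delta N$ members, and each remaining member has weight at most $\xi$ to them.

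### 5.3 Updating the pieces

Consider a batch of size $U$.

**Step 1: marking.** Apply the batch. *Mark* each vertex that changed type or is incident to more than $\theta$ of the batch's updates. Expel the marked vertices, of which there are at most $3U/\theta$.

An edge or arc is *quiet at* its endpoint $v$ if $v$ was not marked in the batch that inserted it. We will use the following repeatedly.

**(Q)** At most $\ell\theta$ edges and arcs are quiet at $v$. If $v$ is a member of a piece, then every other edge or arc at $v$ was present when that piece was created.

**Step 2: clients.** For $j=1,\dots,i$ in turn, let $S$ be the set of loose type-$j$ clients marked or released in this batch. Each of them will either join a piece or receive a set of *usable* arcs. Repeat the following round until $S$ is empty.

1. Each client of $S$ with at least $c/4$ outgoing arcs that are quiet at their heads declares those arcs usable and leaves $S$.
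2. Draw a set $R$ containing each vertex independently with probability $p$, revealing membership only as needed. Let $H$ consist of the arcs from $S$ to vertices of $R$ that are not members of pieces of rank at most $j$.
3. For each head type in turn, apply Proposition 2 with parameter $d$ to the arcs of $H$ that have this head type and avoid the pieces just found. Expel the vertices of the new pieces from their old pieces, and give the new pieces rank $j$. Remove their clients from $S$.
4. Each remaining client with at least $pc/32$ arcs of $H$ avoiding the new pieces leaves $S$. Among those arcs, it declares usable the ones that Proposition 2 oriented toward it.

A client leaving in item 4 gets at least $pc/32-kd\ge pc/64$ usable arcs. In one round, item 4 makes at most $d$ arcs into any given head usable.

**Lemma 9.** *Whp each round at least halves $|S|$. Consequently, over all batches there are at most $\ell^3$ rounds and at most $\ell^3$ calls to Expel.*

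*Proof.* Assume inductively that the claim holds for all earlier rounds. By (C), each earlier set $R$ contained at most $2pc+\ell^2$ of the out-neighbours that any given vertex had at that time.

Consider a client that survives item 1. Suppose one of its arcs is not quiet at its head, and that head is a member of a piece of rank at most $j$. The head has type larger than $j$, so it belonged to the set $R$ of the round that created the piece. By (Q), the arc was present then. So there are at most $\ell^3(2pc+\ell^2)\le c/8$ such arcs.

At least $c/2-c/4-c/8=c/8$ of the client's arcs therefore have heads outside pieces of rank at most $j$. Whp at least $pc/16$ of them lie in $H$.

A client that stays in $S$ thus has at least $pc/32$ arcs into the new pieces. Those pieces contain at most $|S|$ heads, each of in-degree at most $\rho c$. So at most $32\rho|S|/p\le|S|/2$ clients stay. Each type therefore needs at most $\ell+1$ rounds per batch. ∎

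During the turn of type $j$, only pieces of rank larger than $j$ lose members. Hence all releases of type-$j$ clients in a batch precede that turn.

**Step 3: ordinary vertices.** Let $S$ be the set of loose ordinary vertices marked or released in this batch. Apply Proposition 2 with parameter $d$ to the edges that join two loose vertices and touch $S$. The new pieces have rank $\infty$. Since $S$ covers their edges, (P1) shows that they contain at most $3|S|$ vertices.

**Step 4: ports.** Split each side of each new piece into $\lceil N/s\rceil\le2N/s$ fixed *bins* of size at most $s$. Every bin has a *port*, which is a member on the same side but need not lie in the bin. If a bin is new or its port has been released, it draws a uniformly random non-port member of its side as its port.

By (E) and Lemma 9, each draw has at least $N/2$ options. By (C), for any numbers $a_v\in[0,1]$ fixed before this step, whp
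$$\sum_{v\text{ drawn in this step}}a_v\le\frac8s\sum_va_v+\ell^2.\tag{2}$$

Members other than ports are *hidden*. Ports and loose vertices are *visible*. The *image* of a hidden vertex is the port of its bin, and the image of a visible vertex is itself. A vertex and its image have the same type. At most $s+1$ vertices share an image.

A loose client keeps the usable arcs it last received, minus those deleted. For a client that is a port, the usable arcs are its outgoing arcs that are not quiet at it. Let $J$ be the graph induced by the visible ordinary vertices.

**Lemma 10.** *Whp the following hold after Step 4.*

1. *Every visible client has at least $pc/128$ usable arcs. Every vertex is the head of at most $2\ell^3d$ usable arcs of visible clients.*
2. *$J$ has an orientation with out-degrees at most $D:=12\ell\Delta/s$.*

*Proof.* (1) A loose client received usable arcs in the last batch in which it was marked or released. It has since lost at most $\ell\theta\le pc/128$ of them. A port has at least $c/2-\ell\theta$ usable arcs.

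Fix a head. Item 1 of Step 2 accounts for at most $\ell\theta$ usable arcs into it, and item 4 for at most $\ell^3d$. By (Q), a usable arc of a port was present when the port was drawn. By (2), each batch accounts for at most $8\rho c/s+\ell^2\le9d$ such arcs. The total is at most $2\ell^3d$.

(2) Orient each edge that is quiet at some endpoint away from such an endpoint. This contributes out-degree at most $\ell\theta$.

Orient each other edge that has a port as an endpoint toward such a port. The edge was present when that port was drawn. By (2), this contributes at most $\ell(8\Delta/s+\ell^2)$.

Each remaining edge has two loose endpoints, both marked when it was inserted. Consider the last batch in which either endpoint was marked or released. Both have been loose since the start of Step 3 of that batch, so that step oriented the edge. These orientations contribute at most $\ell d$. By (1), the total is at most $D$. ∎

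### 5.4 The next instance

**Step 5: heavy vertices.** Each vertex of $J$ is labelled *light* or *heavy*. Initially all are light, and vertices entering $J$ start light. In batch number $a\le\ell$, repeatedly flip the label of any vertex that violates its condition:

- a light vertex has at most $\left(\frac12+\frac a{4\ell}\right)\Delta'$ light neighbours;
- a heavy vertex has at least $\left(\frac12-\frac a{4\ell}\right)\Delta'$ light neighbours.

We maintain these neighbour counts. The conditions loosen with each batch, so only new vertices and vertices whose counts change need checking.

Call a vertex *changed* if, in this batch, it was marked, was released, joined a piece, became a port, or was flipped.

**Lemma 11.** *At most $Z=\ell^{O(kt)}U/r$ vertices are changed. Steps 1–5 take $\ell^{O(kt)}s^2U$ time.*

*Proof.* By (E), Step 1 marks or releases $\hat O(U/r)$ vertices. In Step 2, the pieces created for one type have at most $2|S|$ vertices in total, where $S$ is the initial set for that type. So each type multiplies the number of marked or released vertices by at most $1+32/\delta$. Steps 3 and 4 add a constant factor. Hence the set $X$ of vertices changed in Steps 1–4 has size $\ell^{O(kt)}U/r$.

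Let $P$ be the set of flipped vertices. When $v\in P\setminus X$ first flips, its count has moved by more than $\Delta'/(4\ell)$ since the previous batch. Edge updates account for at most $\theta$ of this. So $v$ has at least $\Delta'/(8\ell)$ neighbours in $P\cup X$ in the union of the old and new graphs $J$. By Lemma 10,
$$|P\setminus X|\,\frac{\Delta'}{16\ell}\le2D\bigl(|P\setminus X|+|X|\bigr).$$
Since $\Delta'\ge64\ell D$, we get $|P\setminus X|\le|X|$.

Each flip lowers the potential
$$\#\{\text{edges between light vertices}\}+\tfrac12\Delta'\,\#\{\text{heavy vertices}\}$$
by at least $\Delta'/(4\ell)$. The total decrease is at most $2\Delta|P|$. So there are at most $\ell s|P|$ flips, each costing $\hat O(\Delta)$.

The packing calls take $\hat O(Z\Delta^2/d)$ time, and the remaining work is $\hat O(U+Z\Delta)$. The time bound follows from (1). ∎

The level-$(i+1)$ instance has the following types and edges:

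- Visible clients keep their types.
- Heavy vertices become clients of type $i+1$.
- Light vertices are ordinary, and keep the edges among them.
- Hidden vertices are ordinary and isolated.

Its arcs come from *links*. A link is a level-$i$ arc or edge $yx$ chosen by a client $y$ of the next instance. It appears there as the arc from $y$ to the image of $x$.

**Step 6: links.** Discard a link $yx$ if it was deleted, or if $y$, $x$ or the previous image of $x$ is changed. A client of the next instance *refreshes* if it is changed or has lost more than $c'/(2\ell)$ links in this batch. It discards all its links and forms a set of *candidates* as follows.

- Draw one fresh set $R'$ containing each vertex independently with probability $p$. The candidates of a refreshing visible client are its usable arcs with heads in $R'$. Whp there are at least $p^2c/256$.
- Orient the edges between refreshing heavy vertices and light vertices with out-degrees at most $2D$. By Lemma 10, repeatedly removing a vertex of minimum degree does this. The candidates of a heavy vertex are the edges oriented toward it. There are at least $\Delta'/4-2D\ge\Delta'/8$.

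Each refreshing client picks $c'$ links, one at a time. Each pick is uniform among its candidates whose far endpoint has an image it has not yet used. At least half of the candidates are always available, because $(s+1)c'\le p^2c/512$ in the first case and $c'\le\Delta'/16$ in the second.

**Lemma 12.** *Whp the result is a level-$(i+1)$ instance, reached by a batch of size $\ell^{O(kt)}U$. Step 6 takes $\ell^{O(kt)}sU$ time.*

*Proof.* Step 5 bounds the edge degrees. Arcs increase type, because images preserve level-$i$ types and heavy vertices link only to light ones. A client's links have distinct images. A client loses at most $c'/2$ links without refreshing, so its out-degree lies in $[c'/2,c']$.

To bound in-degrees, fix an image $z$ and one batch. By Lemma 10, at most $(s+1)2\ell^3d\le4\ell^3\rho c$ candidates of visible clients have image $z$. At most $2D$ candidates of heavy vertices end at $z$. So the conditional probabilities of picks with image $z$ sum to at most
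$$4\ell^3\rho c\cdot\frac{512c'}{p^2c}+2D\cdot\frac{16c'}{\Delta'}=O(\ell^{43}\rho c').$$
A link's image does not change during its life. Applying (C) and summing over the batches bounds the in-degree by $\ell^{45}\rho c'\le\rho'c'$.

Unchanged clients lose at most $U+2\rho'c'Z\le U+c'Z$ links. Hence $O(\ell)(Z+U/c')$ clients refresh, each in $\hat O(\Delta)$ time. Edge and type changes contribute $O(U+\Delta'Z)$ to the batch size. The total size is $O(\ell)(U+\Delta'Z)$. Both bounds now follow from (1). ∎

### 5.5 Lifting the solution

**Step 7.** Pass this batch to the next solver, and let $M'$ be its solution. Each bin *omits* one vertex:

- If $M'$ uses a link $yx$ where $x$ is a hidden member in that bin, the bin omits $x$. There is at most one such link, since they all use the bin's port in $M'$.
- Otherwise the bin omits its port.

The state of a piece consists of its members that are not omitted.

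**Lemma 13.** *Whp every state is admissible.*

*Proof.* Distinct bins omit distinct members, and the two sides have equally many bins. So the sides of the state have equal size, at least $N-\ell^3\delta N-2N/s\ge N/2$.

A member starts with weighted degree at least $1-\xi$. It loses weight in four ways.

- Deleted edges cost at most $\ell\theta/r=\ell\xi$, since the member has not been marked since the piece was created.
- Released vertices cost at most $\ell^3\xi$, by (E).
- Ports cost at most $\ell(16/s+\ell^2/r)\le\xi$, by (2) applied to its edge weights multiplied by $r$.
- Omitted hidden vertices cost at most $\ell(4p+\ell^2/r)\le\xi$. Indeed, joining a piece discards all links to a vertex. So each omitted hidden vertex lies in one of at most $\ell$ sets $R'$ drawn *after* the piece was created, and (C) applies to each set.

The remaining weighted degree is at least $1-\ell^4\xi=1-\ell^{-12}$. ∎

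The last two bounds cover all vertices that could be omitted, so they hold however $M'$ is chosen.

Maintain a perfect matching of each state by Proposition 6. Let $M$ consist of these matchings together with $M'$, with each arc of $M'$ replaced by its link.

When a link $yx$ has $x$ hidden, this replacement uses $x$ instead of the port, while the piece uses the port instead of $x$. So $M$ is a matching, and
$$V(M)=V(M')\cup\{\text{hidden vertices}\}.$$
In particular, $M$ covers all clients, all hidden vertices and all heavy vertices. Any edge without a hidden or heavy endpoint joins two light vertices, and $M'$ covers one of them. Thus $M$ is a solution.

The states change only through changed vertices, deleted edges, and $O(1)$ vertices per change of $M'$. The number of changes of $M'$ is at most the next solver's running time, which is $\ell^{O(kt)}TU$. Initializing new pieces takes $\hat O(Z\Delta)$ time. With Lemmas 11 and 12, this proves Proposition 8. ∎

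## 6. The last level

At level $k$ we have $\Delta_k\le s^4$, $c_k\ge s^2$ and $\rho_k=1/\lambda$.

**Lemma 14.** *There is a level-$k$ solver of cost $\hat O(s^4)$.*

*Proof.* After a batch of size $U$, remove deleted edges and arcs from the matching. This leaves $O(U)$ uncovered clients.

To cover such a client, walk from it as follows, keeping the matching fixed. From the current client, choose a uniformly random out-neighbour $x$. Stop if $x$ is unmatched or its mate is ordinary. Otherwise continue from the mate of $x$.

A client can be entered only through its mate. So the transition matrix between clients has column sums at most $\rho_kc_k\cdot2/c_k\le1/4$. The walk therefore survives $\ell$ steps with probability at most $n4^{-\ell}=1/n$.

The probability that it chooses an already visited vertex within $\ell$ steps is $O(\ell^2/c_k)=o(1)$. If it does not, the mates it reaches are also new. Hence, with probability $1-o(1)$, it gives a simple alternating path of length at most $2\ell$.

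Repeat until such a path is found, and flip it. This covers the client and uncovers at most one vertex, which is ordinary.

Finally, consider the $O(U)$ ordinary vertices that became uncovered or received a new edge. For each one that is still uncovered, scan its at most $\Delta_k$ edges and match it if possible. ∎

Applying Proposition 8 $k$ times gives a level-0 solver of cost
$$T_0=\ell^{O(k^2t)}s^4=2^{O(\ell^{8/9}\log\ell)}.\tag{3}$$

## 7. From batches to single updates

*Proof of Theorem 1.* Let $a=\lceil\sqrt\ell\,\rceil$ and $\beta=4^a$, so that $\beta^a\ge n^2$. Let $G_x$ be the graph after $x$ updates, with $G_x$ empty for $x\le0$.

For $0\le j\le a$, a *$j$-checkpoint* is a multiple $x$ of $\beta^j$. If $j<a$, its *parent* is the $(j+1)$-checkpoint $\beta^{j+1}(\lfloor x/\beta^{j+1}\rfloor-1)$. Its *batch* turns the parent's graph into $G_x$. If $j=a$, its batch builds $G_x$ from the empty graph.

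This batch has size at most $2\beta^{j+1}$. It can be computed in $\hat O(\beta^{j+1})$ time from the update log and, for $j=a$, the edge list at the previous $a$-checkpoint.

Applying the $a+1\le\ell$ batches on the path down to the $0$-checkpoint $x$ gives a maximal matching of $G_x$. We log memory writes, so the most recent batch can be undone in time proportional to its processing time.

**Amortized time.** Use one solver. When $x$ increases, undo the batches that are no longer on the path, and apply the new ones. Each checkpoint is applied at most once, so the amortized time is $O(a\beta T_0)$.

**Worst-case time.** Give the $j$-checkpoint $x$ the colour $(x/\beta^j)\bmod3$. Keep one solver for each vector in $\{0,1,2\}^{a+1}$, which prescribes a colour for each $j$. A solver handles a checkpoint if that checkpoint and all its ancestors have the prescribed colours.

To handle the $j$-checkpoint $x$, the solver undoes any batches of $j'$-checkpoints with $j'\le j$ that are still present. It then applies the batch of $x$. This job costs $O(\beta^{j+1}T_0)$, and we spread it evenly over updates $x,\dots,x+\beta^j-1$.

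The children of $x$ lie in $[x+\beta^j,x+2\beta^j)$, so their jobs start after the job of $x$ ends. By induction, the jobs of $x$ and all its descendants run within $[x,x+3\beta^j)$. Two $j$-checkpoints of the same colour are at least $3\beta^j$ apart. Therefore a solver's jobs never overlap, and each job finds its ancestors' batches in place.

The job of the $0$-checkpoint $x$ finishes during update $x$. We point to the matching of the solver that ran it. The time per update is $O(3^{a+1}\beta T_0)$. By (3), both bounds have the claimed form.

**Adaptivity and correctness.** Each batch is fixed before the random bits used to process it are drawn. All our estimates hold conditioned on the entire past, including undone computations. They therefore hold against an adversary that sees the whole state.

If a step cannot be carried out or exceeds its time budget, switch to recomputing a greedy maximal matching after each update. Whp this never happens. If all steps finish, the output is correct whether or not the probabilistic estimates held. Indeed, the last level returns a solution, the repaired matchings have no false pairs, and the lifting argument is deterministic. Hence the output is always a maximal matching. ∎

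## References

1. D. Wajc. Rounding dynamic matchings against an adaptive adversary. STOC 2020.
2. P. Kiss. Deterministic dynamic matching in worst-case update time. ITCS 2022. arXiv:2108.10461.
3. S. Bhattacharya, P. Kiss, A. Sidford, D. Wajc. Near-optimal dynamic rounding of fractional matchings in bipartite graphs. STOC 2024. arXiv:2306.11828.
4. S. Baswana, M. Gupta, S. Sen. Fully dynamic maximal matching in $O(\log n)$ update time. FOCS 2011.
5. S. Solomon. Fully dynamic maximal matching in constant update time. FOCS 2016.
6. A. Bernstein, S. Forster, M. Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. SODA 2019.
7. O. Neiman, S. Solomon. Simple deterministic algorithms for fully dynamic maximal matching. STOC 2013.
8. A. Bernstein, S. Bhattacharya, P. Kiss, T. Saranurak. Deterministic dynamic maximal matching in sublinear update time. STOC 2025. arXiv:2504.20780.
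9. J. Chuzhoy, S. Khanna, J. Song. A faster deterministic algorithm for fully dynamic maximal matching. STOC 2026. arXiv:2605.00797.
10. A. Goel, M. Kapralov, S. Khanna. Perfect matchings in $O(n\log n)$ time in regular bipartite graphs. STOC 2010.
11. M. Ghaffari, F. Kuhn, H.-H. Su. Distributed MST and routing in almost mixing time. PODC 2017.
12. D. Chakraborti, O. Janzer, A. Methuku, R. Montgomery. Edge-disjoint cycles with the same vertex set. arXiv:2404.07190.
13. D. Spielman, S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
14. S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. FOCS 2010.
15. D. Nanongkai, T. Saranurak. Dynamic spanning forest with worst-case update time: adaptive, Las Vegas, and $O(n^{1/2-\varepsilon})$-time. STOC 2017.
16. W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021.
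17. T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019. arXiv:1812.08958.
18. J. Tropp. User-friendly tail bounds for sums of random matrices. Foundations of Computational Mathematics 12, 2012.
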